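\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\def\PP{\mathbb{P}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}
\def\Aff{\mathbb{A}}\def\Qb{\overline{\mathbb{Q}}}
\def\cO{{\mathcal O}}\def\cQ{{\mathcal Q}}\def\cY{{\mathcal Y}}
\def\ra{\rightarrow}\def\lra{\longrightarrow}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}

\title[Non-algebraic Hodge classes on hypersurfaces]{Non-algebraic integral Hodge classes on hypersurfaces of every degree at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\ge 5$ we construct a smooth hypersurface of degree $d$ in $\PP^5$, defined over a number field, with an integral Hodge class of degree four whose order modulo algebraic classes is $d-1$. In particular the integral Hodge conjecture fails for a quintic fourfold, which is Fano, and for a sextic fourfold, which is Calabi-Yau. The equations come from determinants of morphisms between twisted vector bundles on a quartic surface. We deduce counterexamples in the middle cohomology of hypersurfaces of every degree at least five and every even dimension at least four.
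\end{abstract}

\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, denote by $Z^{2m}(X)$ the group of integral Hodge classes of degree $2m$, modulo the classes of algebraic cycles. It has been known since Atiyah and Hirzebruch \cite{ah} that this group can be nonzero. Koll\'ar \cite{kollar} showed that this happens even for hypersurfaces, whose cohomology has no torsion. His classes lie above the middle degree. In the middle degree, a very general hypersurface of degree at least three and dimension $2m\ge 4$ has no primitive Hodge class, so the problem concerns special hypersurfaces.

The first case is that of a fourfold of degree $d$ in $\PP^5$. Voisin proved that $Z^4(X)=0$ for cubics \cite{voisin07}, and Perry extended this to Gushel-Mukai fourfolds \cite{perry}. For $d\le 5$ the group $Z^4(X)$ is finite by Conte and Murre \cite{cm}, and $Z^6(X)=0$ by H\"oring and Voisin \cite{hv}. For $d=6$ we get a Calabi-Yau fourfold, and in dimension three the integral Hodge conjecture holds for both Fano and Calabi-Yau varieties \cite{voisin06}. In the negative direction, Colliot-Th\'el\`ene and Voisin \cite{ctv} deduced from \cite{cto} that $Z^4$ can be nonzero for a unirational sixfold, and Schreieder \cite{sch19} obtained a unirational fourfold. Those varieties are resolutions of singular quadric bundles. To our knowledge, no example has been published among smooth quintic or sextic fourfolds. We prove:

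\medskip\noindent {\bf Theorem.} {\it
Let $d\ge 5$ and $m\ge 2$. There exists a smooth hypersurface $X\subset\PP^{2m+1}$ of degree $d$, defined over a number field, such that $Z^{2m}(X)$ contains a direct sum of $(d-1)^{m-2}$ cyclic groups of order $d-1$.}

\medskip
So there is a quintic fourfold with a class of order four, and a sextic fourfold with a class of order five. Every integer is the order of some class in $Z^4$ of a smooth hypersurface in $\PP^5$. Since a multiple of each of our classes is algebraic, they also contradict the integral Tate conjecture over $\Qb$, at every prime dividing $d-1$.

\smallskip
We start from a quartic surface $S=\{G=0\}$ in $\PP^3$ with a Brauer class $\beta$ of order $d-1$, which is the residue of a class $\xi$ of degree three on $\PP^3\setminus S$. Our fourfolds have equations
$$\det(y_0\varphi_0+y_1\varphi_1+\varphi)+G(x)h(x,y)=0,$$
where $\varphi_0,\varphi_1,\varphi$ are morphisms between $\beta$-twisted bundles on $S$. The vanishing of the determinant kills $\beta$, so that $\xi$ becomes unramified. The main point is that these hypersurfaces are smooth. The form $h$ is arbitrary, and we use this freedom to prove that $\xi$ gives a non-algebraic class.

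Producing unramified classes by killing residues is the method of Colliot-Th\'el\`ene and Ojanguren \cite{cto}. Detecting them by specialization to a fibration with a section is an idea of Schreieder \cite{sch19,sch21}. Here we also have to check that the class is not divisible, since $X$ is not rationally connected for $d\ge 6$. We specialize to positive characteristic in order to get examples over number fields, as Hassett, Tschinkel and Totaro did for Koll\'ar's construction \cite{totaro}.

\section{A quartic surface}

\noindent {\it Notations}.

We fix $d\ge 5$ and let $r=d-1$. We choose a prime $p>d$ congruent to $1$ modulo $4$, and a place of $\Qb\subset\CC$ above $p$, with residue field $\kappa=\overline{\mathbb F}_p$.

$R_0\subset\Qb$ is the corresponding strict henselization of $\ZZ_{(p)}$. The letter $R$ denotes its integral closure in some finite extension of its fraction field. These rings are excellent discrete valuation rings with residue field $\kappa$, and the union of their fraction fields is $\Qb$.

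Since $R_0$ contains all the roots of unity of order prime to $p$, we omit Tate twists. For a field $F$ over $R_0$ we let $H^i(F)=H^i(F,\ZZ[1/r]/\ZZ)$. Thus $H^2(F)$ is the subgroup of $\Br(F)$ of elements killed by a power of $r$. We identify $\ZZ/r$ with a subgroup of $\ZZ[1/r]/\ZZ$.

\medskip\noindent {\bf Reminder on unramified cohomology}.
Our reference is \cite{ct}. A discrete valuation of $F$, with residue field $k$ in which $r$ is invertible, defines a residue $\partial: H^i(F)\ra H^{i-1}(k)$. Under an extension of valued fields, the residue is pulled back and multiplied by the ramification index. A class $\eta$ with zero residue has a {\it value} in $H^i(k)$. This value is compatible with extensions, and equals $\partial((\varpi)\cup\eta)$ for any uniformizer $\varpi$. For $X$ smooth and projective, $H^3_{nr}(X)$ is the group of degree three classes of its function field with zero residue along every prime divisor of $X$. We need three facts.

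\begin{enumerate}
\item[(U1)] The map $H^i(F)\ra H^i(F(y))$ is injective. Its image consists of the classes with zero residue at every closed point of $\Aff^1_F$ \cite[\S 4.1]{ct}.
\item[(U2)] Let $A$ be an excellent regular local ring of dimension two in which $r$ is invertible, and let $\varpi$ be a regular parameter. Suppose that a class of the fraction field has zero residue at all the height one primes other than $(\varpi)$. Then its residue at $(\varpi)$ has zero residue at the closed point of $A/\varpi$. Indeed the residue maps form a complex \cite[\S 1]{kato}.
\item[(U3)] If $X$ is defined over $\Qb$, then $H^3_{nr}(X)=H^3_{nr}(X_\CC)$ \cite[\S 4.4]{ct}. There is a homomorphism $H^3_{nr}(X_\CC)\ra Z^4(X_\CC)$ whose kernel, $H^3_{nr}(X_\CC,\ZZ)\otimes\ZZ[1/r]/\ZZ$, is divisible \cite[Th\'eor\`eme 3.7]{ctv}.
\end{enumerate}

\medskip\noindent {\bf The Brauer class}.
Van Luijk \cite{vl} found a quartic form with integer coefficients such that any form congruent to it modulo $6$ defines a smooth surface of geometric Picard number one. Among these forms we choose $G\in\ZZ[x_0,\ldots,x_3]$ congruent to $x_0^4+\cdots+x_3^4$ modulo $p$. It defines a K3 surface $S$ over $\Qb$ with $\Pic(S)=\ZZ H$, where $H$ is the hyperplane class. The reduction $S_\kappa$ is smooth. It is ordinary because $p\equiv 1\bmod 4$, so its Picard number is at most $20$.

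Let $\Lambda=H^2(S_\CC,\ZZ)$. By smooth and proper base change,
$$\Lambda/r\Lambda=H^2(S,\ZZ/r)=H^2(S_{R_0},\ZZ/r)=H^2(S_\kappa,\ZZ/r).$$
So any $b\in\Lambda$ defines classes $\beta\in\Br(S)$ and $\beta_\kappa\in\Br(S_\kappa)$, both killed by $r$.

\begin{prop}\label{brauer}
There exists $b\in\Lambda$ with $b\cdot H=0$ and $b^2\equiv -2 \bmod 2r$, such that $\beta$ and $\beta_\kappa$ have order exactly $r$.
\end{prop}

\proof The primitive vector $H$ lies in a hyperbolic plane $U\subset\Lambda$, whose orthogonal is $\Lambda_0\simeq U^{\oplus 2}\oplus E_8(-1)^{\oplus 2}$. The lattice $\Lambda_0$ is generated by vectors of square $-2$, namely the roots of the two copies of $E_8(-1)$ and their sums with isotropic vectors of $U^{\oplus 2}$.

Let $\ell$ be a prime dividing $r$. The quotient $M_\ell$ of $\Lambda\otimes\ZZ_\ell$ by $\Pic(S_\kappa)\otimes\ZZ_\ell$ is the Tate module of $\Br(S_\kappa)$. It is free of rank at least two, and $\Br(S_\kappa)[\ell^k]=M_\ell/\ell^kM_\ell$ for all $k$. Since $\Lambda/(\Lambda_0+\ZZ H)$ is cyclic, the image of $\Lambda_0$ in $M_\ell/\ell M_\ell$ is not zero. So some $b_\ell\in\Lambda_0$ of square $-2$ has a nonzero image.

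Choose $b\in\Lambda_0$ congruent to $b_\ell$ modulo a large power of $\ell$, for every $\ell$ dividing $r$. Then $b^2\equiv -2\bmod 2r$, since $\Lambda$ is even, and $\beta_\kappa$ has order $r$. So has $\beta$, because $\Br(S_\kappa)[r]$ is a quotient of $\Br(S)[r]=\Lambda/(r\Lambda+\ZZ H)$. \qed

\medskip
We fix such a $b$. In the Gysin sequence
$$H^3(\PP^3_{R_0}\setminus S_{R_0},\ZZ/r)\stackrel{\partial}{\lra} H^2(S_{R_0},\ZZ/r)\lra H^4(\PP^3_{R_0},\ZZ/r)=\ZZ/r,$$
the second map is the product with $H$. We can therefore choose a class
$$\xi\in H^3(\PP^3_{R_0}\setminus S_{R_0},\ZZ/r)\qquad\text{such that}\qquad \partial\xi=b \bmod r.$$

\section{Two twisted bundles}

\noindent {\bf Reminder on twisted sheaves}.
We follow \cite{hs,yoshioka}, with the $B$-field $b/r$. A $\beta$-twisted coherent sheaf $E$ on $S_\CC$ has a Mukai vector $v(E)=(n,c,s)\in\ZZ\oplus\Lambda\oplus\ZZ$, where $n$ is the rank and $c-nb/r\in\QQ H$. It is additive in exact sequences, and
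$$\chi(E,E')=-v(E)\cdot v(E'),\qquad (n,c,s)\cdot(n',c',s')=c\cdot c'-ns'-n's.$$
A stable sheaf is simple, hence satisfies $v(E)^2\ge -2$. Conversely, since $S$ has Picard number one, every primitive vector $v$ of this form with $n>0$ and $v^2\ge -2$ is the Mukai vector of a stable torsion free twisted sheaf. This is Yoshioka's theorem \cite[Theorem 3.16]{yoshioka}.

\medskip
Since $\beta$ has order $r$, all ranks are multiples of $r$. Let us call {\it minimal} a torsion free twisted sheaf of rank $r$. Its Mukai vector is $(r,b+tH,s)$ for an integer $t$ that we call its {\it degree}. A minimal sheaf has no nonzero subsheaf of smaller rank, so it is slope stable. For the same reason, a nonzero morphism between minimal sheaves of degrees $t$ and $t'$ is injective. Its determinant is then a nonzero section of $\cO_S(t'-t)$, and in particular $t\le t'$. Finally, the Mukai vectors $v,v'$ of any two minimal sheaves, of degrees $t,t'$, satisfy
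\begin{equation}\label{square}
(v+v')^2=2v^2+2v'^2-4(t-t')^2.
\end{equation}

\begin{prop}\label{bundles}
There exist locally free minimal sheaves $E_0,E_1$ on $S$, of degrees $0$ and $1$, with $v(E_0)^2=-2$ and $v(E_1)^2=2$. Moreover $\Hom(E_0,E_1)$ has dimension at least two.
\end{prop}

\proof Write $b^2+2=2rs$. The vectors $v_0=(r,b,s)$ and $v_1=(r,b+H,s)$ have squares $-2$ and $2$, so they are primitive. By Yoshioka's theorem they are the Mukai vectors of minimal sheaves $E_0,E_1$. If $E_i$ has colength $k$ in its double dual, the Mukai vector of the latter has square $v_i^2-2rk\ge -2$. Since $r\ge 4$ this forces $k=0$, and $E_i$ is locally free. After spreading out and specializing, we may suppose that $E_0$ and $E_1$ are defined over $\Qb$.

We have $\chi(E_0,E_1)=-v_0\cdot v_1=2$, and $\Ext^2(E_0,E_1)$ is dual to $\Hom(E_1,E_0)=0$. This implies the last claim. \qed

\medskip
The next statement will replace global generation in a Bertini argument. Its proof is an adaptation of Reider's method \cite{reider}.

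\begin{prop}\label{evaluation}
Let $x\in S$, and let $Q$ be a quotient of dimension at most two of the fiber of $E_1(1)$ at $x$. Then the evaluation map
$$\Hom(E_0,E_1(1))\lra \Hom(E_{0|x},Q)$$
is surjective.
\end{prop}

\proof Let $K$ be the kernel of $E_1(1)\ra Q$. This is a minimal sheaf of degree $r+1$, with $v(K)^2=2+2r\dim Q\le 2+4r$. It is enough to prove that $\Ext^1(E_0,K)=0$. By Serre duality, this means that every extension
$$0\lra E_0\lra F\lra K\lra 0$$
is split. By (\ref{square}) we have
\begin{equation}\label{negative}
v(F)^2\le -4+(4+8r)-4(r+1)^2=-4r^2-4.
\end{equation}
So $F$ is not slope stable. There is therefore an exact sequence $0\ra F'\ra F\ra F''\ra 0$, where $F'$ and $F''$ are minimal of degrees $r+1-i$ and $i$, with $2i\le r+1$. Since $F'$ has positive degree, it has no nonzero morphism to $E_0$. Hence $F'$ injects in $K$, and $i\ge 0$.

If $i\ge 1$, another application of (\ref{square}) gives
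$$v(F)^2\ge -8-4(r-1)^2=-4r^2+8r-12,$$
which contradicts (\ref{negative}). So $i=0$. Since $E_0\cap F'=0$, the map $E_0\ra F''$ is injective. Its determinant is constant, so it is an isomorphism outside a finite set. But $E_0$ is locally free and $F''$ is torsion free, so it is an isomorphism everywhere. This splits the extension. \qed

\section{The fourfold}

We use coordinates $x_0,\ldots,x_3,y_0,y_1$ on $\PP^5$. Let $L$ be the line $\{x=0\}$, and let $\pi:\PP^5\setminus L\ra\PP^3$ be the projection. The equation $G(x)=0$ defines the cone $C$ over $S$ with vertex $L$, and $C^\circ=C\setminus L$ is a smooth fourfold. All the general choices below are made over $\Qb$.

\subsection{A determinantal threefold}
Choose two independent morphisms $\varphi_0,\varphi_1$ from $E_0$ to $E_1$. The determinant of $\varphi_0$ is a nonzero linear form $a(x)$. We rescale $\varphi_0$ so that $a$ is integral at our place of $\Qb$, with nonzero reduction. For $\varphi\in V=\Hom(E_0,E_1(1))$, consider on $C^\circ$ the morphism
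$$\Phi=y_0\varphi_0+y_1\varphi_1+\varphi:\ \pi^*E_0\lra\pi^*E_1(1).$$
Its determinant is $\sum_{i+j\le r}a_{ij}y_0^iy_1^j$, where $a_{ij}$ is a section of $\cO_S(d-i-j)$ and $a_{r0}=a$. Lifting these sections to polynomials, we obtain a form of degree $d$ on $\PP^5$,
$$f(x,y)=\sum_{i+j\le r}a_{ij}(x)\,y_0^iy_1^j.$$

\begin{prop}\label{threefold}
For $\varphi$ general, the threefold $T=\{f=0\}\subset C^\circ$ is smooth outside a finite set. The class $\pi^*\beta$ vanishes in the function field of each of its components.
\end{prop}

\proof For $k=1,2$, let $\Gamma_k\ra C^\circ$ be the Grassmann bundle of rank $k$ quotients of $\pi^*E_1(1)$. This is a smooth variety of dimension $4+k(r-k)$. Its tautological quotient $\cQ$ is a twisted bundle, and $\mathcal{H}om(\pi^*E_0,\cQ)$ is an ordinary vector bundle of rank $rk$. The morphism $\Phi$ induces a section of the latter, whose zero locus we denote by $T_k$.

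By Proposition \ref{evaluation} this bundle is generated by $V$. So the union of the $T_k$ in $\Gamma_k\times V$ is smooth of codimension $rk$. By generic smoothness, for $\varphi$ general, $T_k$ is empty or smooth of pure dimension $4-k^2$. In particular $T_2$ is finite, so $\Phi$ has corank at most one outside a finite set. Away from this set $\Phi$ is \'etale locally of the form $\mathrm{diag}(1,\ldots,1,g)$, and $T_1\ra T$ is an isomorphism. This proves the first claim. The second one follows since $\cQ$ restricts to a $\pi^*\beta$-twisted line bundle on $T_1$. \qed

\subsection{Smoothness}
We fix such a $\varphi$. For any form $h(x,y)$ of degree $d-4$, let
$$X_h=\{f+Gh=0\}\subset\PP^5.$$
This hypersurface contains $L$, and its intersection with $C^\circ$ is $T$.

\begin{prop}\label{smooth}
For $h$ general, $X_h$ is smooth.
\end{prop}

\proof Outside $C$ this is Bertini's theorem. At a smooth point of $T$, the hypersurface $X_h$ is smooth because it contains $T$ as a Cartier divisor. At each of the finitely many singular points of $T$ we have $dG\ne 0$, so the differential $df+h\,dG$ vanishes for at most one value of $h$ at this point.

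There remains to consider a point $y$ of $L$. The part of $f+Gh$ which is linear in $x$ is $\det(y_0\varphi_0+y_1\varphi_1)$. This linear form is not zero, since $y_0\varphi_0+y_1\varphi_1$ is a nonzero morphism between minimal sheaves. So $X_h$ is smooth at $y$. \qed

\subsection{The unramified class}

\begin{prop}\label{unramified}
Whenever $X_h$ is smooth, $\pi^*\xi$ defines an element of $H^3_{nr}(X_h)$.
\end{prop}

\proof The class $\pi^*\xi$ is defined on $X_h\setminus C$. The only prime divisors along which it can have a residue are thus the closures of the components of $T$. Along such a divisor, the residue is the image of $\pi^*\beta$ in its function field. This is zero by Proposition \ref{threefold}. \qed

\section{Reduction modulo $p$}

Choose $h_0$ such that $X_{h_0}$ is smooth. We let $X=X_h$, for
$$h=h_0+t^{-r}x_0^{d-5}y_1,\qquad t=p^N,$$
where $N$ is a large integer. This is where we need $d\ge 5$. Only finitely many points of the line $h_0+\CC x_0^{d-5}y_1$ give singular hypersurfaces, so $X$ is smooth for $N$ large.

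In the equation of $X$, replace $y_0$ by $y_0/t$ and multiply by $t^r$. This does not affect $\pi$. The only term of $f+Gh_0$ of degree at least $r$ in $y_0$ is $a(x)y_0^r$. So the equation becomes
\begin{equation}\label{model}
a(x)\,y_0^r+G(x)\,x_0^{d-5}y_1+t\,P(t,x,y)=0,
\end{equation}
for a polynomial $P$ that does not depend on $N$. We take $N$ so large that all the coefficients of $tP$ have positive valuation. For $R$ large enough, (\ref{model}) then defines in the chart $x_0=1$ a flat hypersurface of $\Aff^5_R$. Its special fiber has equation
$$a(x)\,y_0^r+G(x)\,y_1=0.$$
It is integral, since this equation is linear in $y_1$ with coprime coefficients. We denote by $\cY$ the smooth locus of this hypersurface over $R$, and by $Y$ the special fiber of $\cY$. We will use two parts of $Y$.

\begin{enumerate}
\item The open set $G\ne 0$ is the product of $\Aff^3_\kappa\setminus S_\kappa$ with the affine line of coordinate $y_0$. In particular $\kappa(Y)=\kappa(\PP^3)(y_0)$.
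\item The equations $G=y_0=0$ define a prime divisor $\Delta$ of $Y$. Indeed, at the generic point of this locus the differential of the equation is $y_1dG\ne 0$. The function field of $\Delta$ is $\kappa(S)(y_1)$. Along $\Delta$, the function $y_0$ is a uniformizer and $G=-ay_0^r/y_1$ vanishes to order $r$.
\end{enumerate}

\begin{prop}\label{detect}
There is a homomorphism $\rho$ from $H^3_{nr}(X)$ to the $r$-torsion of $\Br(\kappa(S))$, such that $\rho(\pi^*\xi)=\beta_\kappa$.
\end{prop}

\proof Let $\eta\in H^3_{nr}(X)$. For $R$ large enough it comes from a class of the function field of $\cY$, which has finitely many nonzero residues on $\cY$. Those along divisors of the generic fiber vanish over $\Qb$, hence after a finite extension of $R$. The residue along $Y$ is a torsion class, and it gets multiplied by the ramification index when we extend $R$. So we may suppose that $\eta$ has zero residue along every prime divisor of $\cY$. Let $\bar\eta\in H^3(\kappa(Y))$ be its value along $Y$. Two representatives of $\eta$ agree over a larger $R$, so $\eta\mapsto\bar\eta$ is a well defined homomorphism.

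If $\varpi$ is a uniformizer of $R$, the only possible residue of $(\varpi)\cup\eta$ on $\cY$ is $\bar\eta$, along $Y$. We apply (U2) to the local ring of $\cY$ at a codimension one point of $Y$. This shows that $\bar\eta$ has zero residue along every prime divisor of $Y$.

By (1) and (U1), we deduce that $\bar\eta=\pi^*\eta_0$ for a unique class $\eta_0\in H^3(\kappa(\PP^3))$. We define $\rho(\eta)\in H^2(\kappa(S))$ as the residue of $\eta_0$ along $S_\kappa$. By (2), the residue of $\bar\eta$ along $\Delta$ is the image of $r\rho(\eta)$ in $H^2(\kappa(S)(y_1))$. This residue is zero, so $r\rho(\eta)=0$ by (U1).

Finally, $\xi$ is defined on $\PP^3_{R_0}\setminus S_{R_0}$, so $\pi^*\xi$ is defined on the open set $G\ne 0$ of $\cY$. For $\eta=\pi^*\xi$, the class $\eta_0$ is therefore the restriction of $\xi$ to the generic point of $\PP^3_\kappa$. Its residue along $S_\kappa$ is $\beta_\kappa$. \qed

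\begin{coro}\label{fourfold}
The image of $\pi^*\xi$ in $Z^4(X)$ has order exactly $d-1$.
\end{coro}

\proof This image is killed by $r$. Since $\rho$ is killed by $r$, it vanishes on every divisible subgroup. By (U3) it factors through the image of $H^3_{nr}(X)$ in $Z^4(X)$. But $\Br(S_\kappa)$ injects in $\Br(\kappa(S))$, so $\rho(\pi^*\xi)=\beta_\kappa$ has order $r$ by Proposition \ref{brauer}. \qed

\medskip
This proves the Theorem for $m=2$.

\section{Higher dimensions}

We now add two variables at a time, as in the inductive description of Fermat varieties by Shioda and Katsura \cite{sk}. Let $X=\{F=0\}\subset\PP^{2m+1}$ be any smooth hypersurface of degree $d$. Then
$$X'=\{F+u^d-v^d=0\}\subset\PP^{2m+3}$$
is smooth, and defined over the same field.

\begin{prop}\label{induction}
The group $Z^{2m+2}(X')$ contains a direct sum of $d-1$ copies of the $(d-1)$-torsion of $Z^{2m}(X)$.
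\end{prop}

\proof Let $q:J\ra X$ be the $\PP^2$-bundle whose fiber over $x$ is the plane spanned by $x$ and the line with coordinates $u,v$. It has a natural map to $\PP^{2m+3}$. The pull-back of $X'$ by this map is the divisor $P_1+\cdots+P_d$, where $P_i$ is the $\PP^1$-bundle $\{u=\zeta_iv\}$ and $\zeta_1,\ldots,\zeta_d$ are the $d$-th roots of unity. Denote by $q_i:P_i\ra X$ and $g_i:P_i\ra X'$ the two projections. The maps
$$A_i=g_{i*}q_i^*:H^{2m}(X,\ZZ)\ra H^{2m+2}(X',\ZZ),\qquad B_i=q_{i*}g_i^*:H^{2m+2}(X',\ZZ)\ra H^{2m}(X,\ZZ)$$
are induced by algebraic correspondences. So they descend to $Z^{2m}(X)$ and $Z^{2m+2}(X')$.

For $i\ne j$ the maps $g_i$ and $g_j$ are transverse, with fiber product $\{u=v=0\}\simeq X$. Hence $B_jA_i$ is the identity. On the other hand, $(A_1+\cdots+A_d)(\gamma)$ is the restriction to $X'$ of the push-forward of $q^*\gamma$ to $\PP^{2m+3}$, so it is always algebraic. Therefore $A_1+\cdots+A_d$ vanishes on $Z^{2m}(X)$, and $B_iA_i=1-d$ on this group. We deduce that on $Z^{2m}(X)$,
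$$(B_d-B_j)A_i=d\,\delta_{ij}\qquad \text{for } 1\le i,j\le d-1.$$
Multiplication by $d$ is the identity on the $(d-1)$-torsion. So $(A_1,\ldots,A_{d-1})$ is injective on the sum of $d-1$ copies of this subgroup. \qed

\medskip
The Theorem follows from Corollary \ref{fourfold} and Proposition \ref{induction}, by induction on $m$.

\medskip\noindent {\it Remark}. Our construction says nothing about degrees three and four. The term $Gx_0^{d-5}y_1$, which makes the special fiber rational over $\PP^3$, does not exist in these degrees.

\medskip\noindent {\it Question}. The order $d-1$ is imposed on us, since it is the degree of the plane curves in which $X$ is fibered by the projection from $L$. Can the group $Z^4$ of a smooth quintic fourfold contain an element of order three or five?

\end{document}
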